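\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\Os}{\mathcal O_*}
\newcommand{\vu}{v^{\mathrm u}}
\newcommand{\vs}{v^{\mathrm s}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\labelenumi}{(\alph{enumi})}

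\title{Extensive chaos in a stochastic Ginzburg--Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the complex Ginzburg--Landau equation on a circle, with additive space-time white noise and a spatially periodic gain made of $N$ identical wells. We prove that for strong shear, well-separated wells and a gain close to threshold, the equation has exactly $N$ positive Lyapunov exponents, and that all exponents are bounded away from zero. Neither the admissible parameters nor the size of this gap depend on $N$. Consequently, the sum of the positive exponents and the Lyapunov dimension are bounded above and below by multiples of the volume. This establishes for a stochastic PDE the extensivity of chaos predicted by Ruelle. The proof splits the solution in each well into a slow mode and a transverse part, and controls the rare regions where hyperbolicity fails by a multiscale analysis in space-time.
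\end{abstract}

\noindent{\small{\it \/} \\
2020 {\it Mathematics Subject Classification.\/} 60H15, 37H15 (primary), 35Q56, 37L30 (secondary).}

\section{Introduction}

Many dissipative systems driven out of equilibrium are disordered in both space and time. When such a system is large, each region is expected to contribute its own unstable directions. The number of positive Lyapunov exponents, their sum and the associated dimension should then be proportional to the volume. This property is known as extensive chaos.

The prediction goes back to Ruelle~\cite{Ru}. It has been confirmed numerically for the Kuramoto--Sivashinsky equation~\cite{Ma} and for Rayleigh--B\'enard convection~\cite{EMPE}, and is often taken as the definition of spatio-temporal chaos; see the review~\cite{CH}.

Extensive \emph{upper} bounds are well understood. For Ginzburg--Landau equations they were obtained by Collet and Eckmann~\cite{CE}, and by Rougemont~\cite{Ro} in the presence of noise. Lower bounds are harder. They are known for lattices of weakly coupled, uniformly expanding maps, following Bunimovich and Sinai~\cite{BS}. For PDEs, Mielke and Zelik~\cite{MZ} constructed space-time chaos in a Swift--Hohenberg equation with space-time periodic forcing, and Turaev and Zelik~\cite{TZ} did so in a Ginzburg--Landau equation. These constructions produce special invariant sets made of pulses. They do not describe the statistical state reached from general initial data.

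For a noisy system, the relevant exponents are those of the stationary solution. A positive top exponent has been obtained for the Hopf normal form by Chemnitz and Engel~\cite{ChE} and by Baxendale~\cite{Ba}, and for the Lorenz~96 and Galerkin--Navier--Stokes systems in~\cite{BBPS,BPS}, under a smallness condition on the damping that depends on the dimension. For stochastic PDEs (SPDEs), the work~\cite{GT} proves negativity of the top exponent for certain gradient systems, \cite{HPRY} gives a finite but negative lower bound for the Navier--Stokes equations, and~\cite{LLL,PR} prove unique ergodicity of the associated projective process. We are not aware of an earlier lower bound proportional to the volume for the number of positive exponents of an SPDE with non-degenerate additive noise.

This article proves such a bound for the complex Ginzburg--Landau equation
\begin{equation}\label{eq:CGL}
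\dd U=\bigl[\partial_x^2U+\mu(x)U-(1+\ii\beta)|U|^2U\bigr]\dd t+\eps\sigma\,\dd W(t,x)
\end{equation}
on a circle of length $N\ell$. Here $W$ is a complex cylindrical Wiener process, and the gain $\mu$ is smooth and $\ell$-periodic, with one amplifying region, or well, per period. The results are the following.
\begin{itemize}
\item Proposition~\ref{prop:perp} shows that in each well, the solution is close to a multiple of a fixed profile, uniformly in $N$ and in the initial condition.
\item Theorem~\ref{thm:main} states that for large $\beta$ and small $\eps$, there are exactly $N$ positive Lyapunov exponents for every $N\geq1$, with a gap around zero that is uniform in $N$.
\item Corollary~\ref{cor:ext} shows that the sum of the positive exponents and the Lyapunov dimension both have order $N$.
\end{itemize}

Our starting point is the method used by Berglund and Nader~\cite{BN} to analyse stochastic resonance. They separate one slow mode from a transverse part, control the latter pathwise by Gaussian estimates on the linear equation and deterministic estimates on the remainder, and thereby transfer results on a stochastic differential equation (SDE) to the SPDE. We apply this splitting in every well, both to the solution and to its linearisation.

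The splitting describes a fixed space-time box with high probability. Lyapunov exponents, however, involve infinite time, and exceptional boxes occur with positive density. To deal with them, we express hyperbolicity as the invertibility of an operator on space-time, as is classical for exponential dichotomies~\cite{He}. We then use the multiscale analysis developed for Anderson localisation~\cite{FS,DK}. Resonances are excluded by Cartan's estimate, an idea taken from Bourgain, Goldstein and Schlag~\cite{BGS} and Bourgain~\cite{Bo}. What makes this possible for a nonlinear SPDE is that any sample path can be turned into a uniformly hyperbolic one by a local, finite-dimensional Cameron--Martin shift (Lemma~\ref{lem:repair} and Corollary~\ref{cor:ref}).

Section~\ref{sec:results} states the assumptions and results. Section~\ref{sec:paths} contains the sample-path estimates, Section~\ref{sec:lin} deals with the linearised equation, and Section~\ref{sec:msa} carries out the induction on scales. Appendix~\ref{app} lists three classical inequalities.

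\subsection*{Notations}

We identify $\mathbb C$ with $\R^2$, and dimensions are real dimensions. The constants $c,C>0$ may change from line to line. They never depend on $\eps$, on $N$ or on the initial condition, and $\eps$ is always assumed small. For a random variable $Y$, we write $Y=\Os(a)$ if $\E|Y|^q\leq C_qa^q$ for every $q\geq1$, with the same uniformity. The norm of $L^2$ and the operator norm are denoted by $\norm\cdot$, and $s_1(A)\geq s_2(A)\geq\dots$ are the singular values of a compact operator $A$. Norms of $A^{-1}$ are infinite if $A$ is not invertible.

\section{Main results}\label{sec:results}

\subsection{The set-up}

\begin{assumption}[Shape of a well]\label{as:well}
The function $g\in\mathcal C_c^\infty(\R,\R)$ is such that the top of the spectrum of $\partial_x^2-1+g$ in $L^2(\R)$ is equal to $0$.
\end{assumption}

A suitable multiple of any non-zero, non-negative bump function will do. The value $0$ is then a simple isolated eigenvalue. Its normalised positive eigenfunction $e_\infty$ decays exponentially, and we set $\nu=\int e_\infty^4\,\dd x$. Given $\eps>0$ and $N\geq1$, let
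\[
\ell=\eps^{-1/2}\;,\qquad \T=\R/N\ell\Z\;,\qquad
\cL=\partial_x^2-1+\sum_{j\in\Z}g(x-j\ell)\;.
\]
We consider~\eqref{eq:CGL} on $\T$ with $\partial_x^2+\mu=\cL+\eps$, for fixed $\sigma>0$ and $\beta\geq1$. The real and imaginary parts of $W$ are independent standard cylindrical Wiener processes. Put $\varkappa=1+\ii\beta$. Since the law of the noise is invariant under rotations, the substitution $U(t)=\sqrt\eps\,\e^{-\ii\beta\eps t}u(\eps t)$ gives
\begin{equation}\label{eq:SPDE}
\dd u=\Bigl[\frac1\eps\cL u+f(u)\Bigr]\dd t+\sigma\,\dd W\;,\qquad f(u)=\varkappa(1-|u|^2)u\;.
\end{equation}
This equation defines a Markov process on $\mathcal C(\T)$, which has ergodic invariant probability measures. This follows from the standard theory~\cite{DZ}, the required a priori bound being given by the maximum principle once the stochastic convolution is subtracted. We write $(\cF_t)$ for the filtration.

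The linearisation of~\eqref{eq:SPDE} is
\begin{equation}\label{eq:lin}
\partial_tv=\frac1\eps\cL v+\varkappa v+V(t,x)v
\end{equation}
with $V=Q(u)$, where $Q(u)v=-\varkappa(2|u|^2v+u^2\bar v)$. Thus $Q(u)$ is a real $2\times2$ matrix, quadratic in $u\in\R^2$. Let $J_V(t,s)$ be the propagator of~\eqref{eq:lin} in $L^2(\T)$. For a stationary ergodic solution $u$, the Lyapunov exponents
\[
\lambda_i=\lim_{t\to\infty}\frac1t\log s_i\bigl(J_{Q(u)}(t,0)\bigr)\in[-\infty,\infty)
\]
exist almost surely and are deterministic~\cite{Ru2}. The integrability needed for this follows from Proposition~\ref{prop:perp} and Lemma~\ref{lem:lin}(a). The exponents of~\eqref{eq:CGL} are the numbers $\eps\lambda_i$.

\subsection{Dynamics in one well}

For $j\in\Z/N\Z$, let $I_j=j\ell+[-\ell/2,\ell/2)$. Multiply $e_\infty$ by a smooth cut-off at scale $\ell$, equal to $1$ for $|x|\leq\ell/8$ and to $0$ for $|x|\geq\ell/4$. Normalising in $L^2$ and translating by $j\ell$, we obtain functions $e_j$ with $\norm{\cL e_j}\leq C\e^{-c\ell}\leq\eps^2$. Let $\Pi$ be the orthogonal projection on their span, and write
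\[
u(t,x)=\sum_jz_j(t)e_j(x)+u_\perp(t,x)\;,\qquad u_\perp=(1-\Pi)u\;.
\]
A \emph{cell} is a set $\alpha=[k,k+1)\times I_j$, identified with $(k,j)\in\Z\times\Z/N\Z$. We call $j$ its \emph{column}.

\begin{prop}[Transverse dynamics]\label{prop:perp}
For any solution of~\eqref{eq:SPDE} started at time $0$ and any cell $\alpha=(k,j)$ with $k\geq1$,
\[
\sup_{k\leq t\leq k+1}\norm{u(t)}_{L^2(I_j)}+\norm u_{L^4(\alpha)}=\Os(1)\;,\qquad
\norm{u_\perp}_{L^2(\alpha)}=\Os(\eps^{1/4})\;,
\]
uniformly in $\alpha$.
\end{prop}

On bounded time intervals, each $z_j$ is therefore close to a solution of
\begin{equation}\label{eq:SDE}
\dd\zeta=\varkappa(1-\nu|\zeta|^2)\zeta\,\dd t+\sigma\,\dd W_j\;,\qquad W_j=\langle W,e_j\rangle\;.
\end{equation}
This is the Hopf normal form with additive noise.

\begin{assumption}[Shear]\label{as:shear}
The top Lyapunov exponent $\lambda$ of~\eqref{eq:SDE} is positive.
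\end{assumption}

The linear term $\ii\beta\zeta$ can be removed by a rotation and does not affect $\lambda$. Baxendale~\cite{Ba} proved that, the other parameters being fixed, $\lambda/\beta^{2/3}$ has a positive limit as $\beta\to\infty$. Hence Assumption~\ref{as:shear} holds for every $\sigma>0$ and all large $\beta$. Positivity for large shear and small noise was first proved in~\cite{ChE}.

\subsection{Arbitrarily many wells}

Let $\lambda_*=\frac12\sqrt{1+\beta^2}$. By the result just quoted, $0<\lambda<\lambda_*$ for large $\beta$.

\begin{theorem}[Number of unstable directions]\label{thm:main}
Let Assumptions~\ref{as:well} and~\ref{as:shear} hold, and let $0<m<\min\{\lambda,\lambda_*\}$. There exists $\eps_0>0$ such that for all $\eps\leq\eps_0$, all $N\geq1$ and every ergodic invariant measure of~\eqref{eq:SPDE},
\[
\lambda_N\geq m\qquad\text{and}\qquad\lambda_{N+1}\leq-m\;.
\]
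\end{theorem}

Let $D_{\mathrm L}=\max\{n\colon\lambda_1+\dots+\lambda_n\geq0\}$ be the integer part of the Lyapunov dimension.

\begin{cor}[Extensivity]\label{cor:ext}
Under the same conditions,
\[
mN\leq\sum_{i\colon\lambda_i>0}\lambda_i\leq CN\;,\qquad N\leq D_{\mathrm L}\leq CN\;.
\]
\end{cor}

\subsection{Discussion}

The order of the quantifiers is the essential point. All coefficients of the equation are fixed first, and the volume is then arbitrary. The positive exponents have density exactly $1/\ell$ per unit length.

The theorem does not follow from the weakness of the coupling by a continuity argument. Sums of top Lyapunov exponents are in general only upper semicontinuous, and the Hopf normal form is not uniformly hyperbolic. Its stable and unstable directions come arbitrarily close to each other, and at such times the coupling to other wells, or to the transverse part, is no longer negligible. For large $N$, this is happening in many wells at any given time.

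We do not treat a constant gain $\mu$: as in~\cite{MZ}, the equation is invariant only under discrete translations. Nor do we prove the finer prediction in~\cite{Ru} that the whole distribution of exponents per unit volume converges.

\section{Proofs: sample-path estimates}\label{sec:paths}

\subsection{Linear case}

We will often use Agmon's inequality, in the form
\begin{equation}\label{eq:Agmon}
\norm v_{L^\infty(I_j)}^2\leq C\norm v_{L^2(I_j)}\bigl(\norm v_{L^2(I_j)}+\norm{v_\perp}_{H^1(I_j)}\bigr)\;.
\end{equation}

\begin{lemma}[Spectral gap]\label{lem:gap}
Let $q_j(v)=c_0\eps^{-1}\norm{v_\perp}_{H^1(I_j)}^2$, with $c_0>0$ small enough. For every real Lipschitz function $\rho$,
\begin{equation}\label{eq:gap}
\frac1\eps\operatorname{Re}\langle\cL v,\rho^2v\rangle\leq-2\sum_jq_j(\rho v)+3\eps\norm{\rho v}^2+\ell^2\norm{\rho'v}^2\;.
\end{equation}
For $a\geq1$, the form $q_j$ on $H^1(I_j)$ has at most $C\sqrt a$ eigenvalues below $a$.
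\end{lemma}

\begin{proof}
We have $\operatorname{Re}\langle\cL v,\rho^2v\rangle=\langle\cL(\rho v),\rho v\rangle+\norm{\rho'v}^2$. Lift $v_\perp$ to $\R$, and apply this identity with translates $\chi_j$ of a cut-off function such that $\sum\chi_j^2=1$, $|\chi_j'|\leq C/\ell$, $\chi_j=1$ for $|x-j\ell|\leq\ell/4$ and $\chi_j=0$ for $|x-j\ell|\geq3\ell/4$. The support of $\chi_jv_\perp$ meets only one well. This function is orthogonal to $e_j$, which is exponentially close to the ground state of that well. Summing over $N$ consecutive $j$ gives $\langle\cL v_\perp,v_\perp\rangle\leq(-c+C\ell^{-2})\norm{v_\perp}^2$. The left-hand side is also at most $-\norm{v_\perp'}^2+C\norm{v_\perp}^2$, hence at most $-2c_0\norm{v_\perp}_{H^1}^2$. Since $\norm{\cL\Pi}\leq\eps^2$, we obtain~\eqref{eq:gap} for $\rho=1$, and then for all $\rho$ by the identity.

If $v$ is orthogonal to $e_j$ and to the first $n$ Neumann eigenfunctions of $I_j$, then $q_j(v)\geq c_0\pi^2n^2\norm v^2_{L^2(I_j)}$. The last claim follows by the min-max principle.
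\end{proof}

A \emph{weight} is a sequence $(\ph_j)$ with $|\ph_{j+1}-\ph_j|\leq M:=\lambda_*+1$. We extend it to a function on $\T$, equal to $\ph_j$ for $|x-j\ell|\leq\ell/4$ and affine in between. Then $\e^\ph$ commutes with $\Pi$, and for $\rho=\e^\ph$ the last term in~\eqref{eq:gap} is at most $C\norm{\rho v}^2$. In weighted $L^2$ norms, replacing this extension by the piecewise constant one only changes constants.

Let $\mathcal A=1-\eps^{-1}\cL$, and let $Z$ solve $\dd Z=-\mathcal AZ\,\dd t+\sigma\,\dd W$ with $Z(0)=0$.

\begin{lemma}[Stochastic convolution]\label{lem:Z}
Uniformly in $t\geq0$ and $j$, one has $\E|Z(t,x)-Z(t,x')|^2\leq C|x-x'|$ and
\[
\norm{Z_\perp(t)}_{L^2(I_j)}=\Os(\eps^{1/4})\;,\qquad
\norm{Z(t)}_{L^4(I_j)}+\sup_{t\leq s\leq t+1}\norm{Z(s)}_{L^2(I_j)}=\Os(1)\;.
\]
\end{lemma}

\begin{proof}
The covariance of $Z(t)$ is bounded by $C\mathcal A^{-1}$, and Lemma~\ref{lem:gap} gives
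\[
\langle\mathcal Av,v\rangle\geq c\norm v_{H^1}^2+c\eps^{-1}\norm{v_\perp}_{H^1}^2\;.
\]
By duality, we get the bound on spatial increments, as well as $\E|\langle Z,e_j\rangle|^2\leq C$ and $\E|Z_\perp(t,x)|^2\leq C\eps$. As $Z$ is Gaussian and $\eps\ell=\eps^{1/2}$, the bounds at fixed time follow.

For the supremum, expand $Z$ in the eigenfunctions $\psi_i$ of $\mathcal A$, with eigenvalues $a_i\geq\frac12$. By~\eqref{eq:Agmon}, $\sum_{a_i\leq a}\psi_i(x)^2\leq C\sqrt a$. The modes are independent Ornstein--Uhlenbeck processes, so
\[
\E|Z(t,x)-Z(s,x)|^2\leq C\sum_i\min\{|t-s|,a_i^{-1}\}\psi_i(x)^2\leq C|t-s|^{1/2}\;.
\]
The same bound holds for $\langle Z,e_j\rangle$, and therefore for $Z_\perp$. For the latter we also have the bound $C\eps$, and thus $C\eps^{1/2}|t-s|^{1/4}$. Hence $\E\norm{Z(t)-Z(s)}_{L^2(I_j)}^2\leq C|t-s|^{1/4}$, and Kolmogorov's criterion applies.
\end{proof}

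\subsection{Nonlinear case}

\begin{proof}[Proof of Proposition~\ref{prop:perp}]
The function $w=u-Z$ satisfies $\partial_tw=\eps^{-1}\cL w+f(w+Z)+Z$, and
\[
w\cdot\bigl(f(w+Z)+Z\bigr)\leq-\tfrac12|w|^4+C\bigl(|w|^2+|Z|^2+|Z|^4\bigr)\;.
\]
Take $\ph_i=-\operatorname{dist}(i,j)$, and set
\[
y=\norm{\e^\ph w}^2\;,\qquad
\mathcal D=\sum_iq_i(\e^\ph w)+\int\e^{2\ph}|w|^4\;,\qquad
\Xi=1+\int\e^{2\ph}\bigl(|Z|^2+|Z|^4\bigr)\;.
\]
Then $\dot y+\mathcal D\leq Cy+C\Xi$ by~\eqref{eq:gap}, and $\Xi(t)=\Os(1)$ by Lemma~\ref{lem:Z}. On each $I_i$ we have $\norm{\Pi w}_{L^2}^3\leq1+C\norm w_{L^4}^4$ and
\[
\norm{w_\perp}_{L^2}^3\leq\ell^{1/2}\norm w_{L^4}^2\norm{w_\perp}_{L^2}\leq\norm w_{L^4}^4+\ell\norm{w_\perp}_{L^2}^2\;.
\]
Since $\ell\leq\eps^{-1}$ and $\sum_i\e^{2\ph_i}\leq C$, Jensen's inequality gives $\mathcal D\geq cy^{3/2}-C$. Therefore
\[
\dot y+\tfrac12\mathcal D+cy^{3/2}\leq C\Xi\;.
\]
Comparing $y(t)-C\int_{k-1}^t\Xi$ with solutions of $\dot r=-cr^{3/2}$, we find $y(t)\leq C(t-k+1)^{-2}+C\int_{k-1}^t\Xi$, whatever the value of $y(k-1)$. Thus $\sup_{[k,k+1]}y$ and $\int_k^{k+1}\mathcal D$ are $\Os(1)$. Together with Lemma~\ref{lem:Z}, this proves the proposition. It also shows that $\norm{\partial_xw}_{L^2(\alpha)}=\Os(1)$.
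\end{proof}

\subsection{Repairing a cell}

Define the \emph{reference field} $u_*=z_*\sum_je_j$, where $z_*=(2\nu)^{-1/2}$. It is not a solution of~\eqref{eq:SPDE}. It is chosen because
\begin{equation}\label{eq:saddle}
\bigl(\varkappa+\nu Q(z_*)\bigr)v=-\tfrac12\varkappa\bar v
\end{equation}
is a symmetric map with eigenvalues $\pm\lambda_*$. For functions on a cell $\alpha$, let $[y]_\alpha$ be the norm of $L_t^4L_x^2(\alpha)$. For smooth, compactly supported $h$, set
\[
\norm h_\cK^2=\int\bigl(\norm h_{H^1}^2+\norm{\partial_th}_{H^1}^2+\norm{\eps^{-1}\cL h}^2\bigr)\dd t\;.
\]
This Hilbert norm controls $\sup_t\norm{h(t)}_{H^1}$.

\begin{lemma}[Repair map]\label{lem:repair}
Fix $\eta\in(0,1)$, on which constants may depend. For each cell $\alpha$, there are measurable maps $u\mapsto\cR u$ and $u\mapsto X_\alpha(u)\in[1,\infty]$, defined on continuous functions on the closure of $\alpha$, and deterministic spaces $E_\alpha(X)$ of smooth functions supported in the interior of $\alpha$, with $\dim E_\alpha(X)\leq CX^C$, such that the following holds.
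\begin{enumerate}
\item $[\cR u-u_*]_\alpha\leq\eta$ for all $u$.
\item $X_\alpha(u)\geq\sup_t\norm{u(t)}_{L^2(I_j)}+\norm u_{L^4(\alpha)}$. In the situation of Proposition~\ref{prop:perp}, $X_\alpha(u)=\Os(1)$.
\item If $X_\alpha(u)\leq X$, then $\cR u-u\in E_\alpha(X)$ and $\norm{\cR u-u}_\cK\leq CX^C$. If also $[u'-u]_\alpha\leq\eta/8$, then
\[
\norm{(\cR u'-u')-(\cR u-u)}_\cK\leq CX^C[u'-u]_\alpha\;.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Divide an interval into $n$ equal pieces, and let $\mathrm{Av}_n$ replace a function by its average on each piece. Let $0\leq\chi\leq1$ be smooth, vanish near the ends of the pieces, and equal $1$ outside a proportion $1/n$ of each piece, with derivatives polynomially bounded in $n$. The operator $\mathcal M_n=\chi\,\mathrm{Av}_n\,\chi$ is a contraction in every $L^q$.

In the space variable, put $S_n=\Pi$ if $n<1/\eps$, and $S_n=\mathcal M_{n^2}$ otherwise. Let $P_n$ be the composition of $S_n$ with $\mathcal M_{n^A}$ acting in time, where $A$ is a large fixed integer. The rank of $P_n$ and its norm from $L^2(\alpha)$ to $\cK$ are at most $Cn^C$. For $n<1/\eps$ this uses $\norm{\cL e_j}\leq\eps^2$, and otherwise it uses $\ell\leq\eps^{-1}\leq n$.

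Let $y=u-u_*$, where $u$ is a solution. We claim that $\norm{y-S_ny}_{L^2(\alpha)}=\Os(n^{-1/4})$. For $n<1/\eps$, this is Proposition~\ref{prop:perp}. Otherwise, the norm is at most $2\norm{(1-\chi)y}_{L^2(\alpha)}+\norm{y-\mathrm{Av}_{n^2}y}_{L^2(\alpha)}$. The first term is bounded by $2(\ell/n^2)^{1/4}\norm y_{L^4(\alpha)}$. The second is $\Os(n^{-1/2})$, by the bounds on $\partial_xw$ and on the spatial increments of $Z$.

Next, test~\eqref{eq:SPDE} against the smooth functions defining $S_n$. Since the cubic term is $\Os(1)$ in $L^{4/3}(\alpha)$, the norm of $S_ny$ in $\mathcal C_t^{1/4}L_x^2$ is $\Os(n^C)$, with $C$ independent of $A$. For $A$ large, we conclude that $\norm{y-P_ny}_{L^2(\alpha)}=\Os(n^{-1/4})$. Interpolation with $L_t^\infty L_x^2$ gives $[y-P_ny]_\alpha=\Os(n^{-1/8})$. Summing high moments over $n$ shows that (b) holds for
\[
X_\alpha(u)=1+\sup_t\norm{u(t)}_{L^2(I_j)}+\norm u_{L^4(\alpha)}+\sup_{n\geq1}n^{1/16}[y-P_ny]_\alpha\;.
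\]
Finally, let $\vartheta(s)=\min\{1,(2-2s)_+\}$ and $\vartheta_n=\vartheta([y-P_ny]_\alpha/\eta)$, and define
\[
\cR u=u-\sum_{n\geq1}\omega_nP_ny\;,\qquad\omega_n=\vartheta_n\prod_{i<n}(1-\vartheta_i)\;.
\]
Since $P_ny\to y$, the $\omega_n$ sum to $1$. They vanish unless $[y-P_ny]_\alpha\leq\eta$, which proves (a). In the situation of (c), $\vartheta_n=1$ for $n=\lceil(4X/\eta)^{16}\rceil$, both for $u$ and for $u'$. Only indices up to this $n$ then contribute. We take for $E_\alpha(X)$ the sum of the ranges of the corresponding $P_i$, and (c) follows because $\vartheta$ is Lipschitz.
\end{proof}

The same construction for functions of time alone, with $z_*$ in place of $u_*$ and without $S_n$, defines a map $\cR^0$ independent of $\eps$. We have $\cR(\zeta e_j)=(\cR^0\zeta)e_j$ whenever only indices $n<1/\eps$ contribute.

\section{Proofs: the linearised equation}\label{sec:lin}

From now on, we fix $m_0$ with $m<m_0<\min\{\lambda,\lambda_*\}$.

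\subsection{Deterministic case}

In this subsection $V$ is any matrix-valued potential. We allow complex entries, in which case~\eqref{eq:lin} acts on the complexification of $L^2(\T,\R^2)$. Let $\norm V_*=\sup_{t,j}\norm{V(t)}_{L^1(I_j)}$ and $V_*=Q(u_*)$. By~\eqref{eq:Agmon} and~\eqref{eq:gap}, if $v$ solves~\eqref{eq:lin} and $w=\rho v$, then
\begin{equation}\label{eq:energy}
\frac12\frac{\dd}{\dd t}\norm w^2\leq\sum_j\Bigl[C\bigl(1+\norm V_{L^1(I_j)}^2\bigr)\norm w_{L^2(I_j)}^2-q_j(w)\Bigr]+\ell^2\norm{\rho'v}^2\;.
\end{equation}
Write $J_V=J_V(1,0)$. Let $J_V^0$ be the operator that annihilates $v_\perp$, and acts on the coefficient of $e_j$ by the time-one propagator of the matrix $\varkappa+\int Ve_j^2\,\dd x$.

\begin{lemma}[Propagators]\label{lem:lin}
Let $K\geq1$ and $\norm V_*,\norm{V'}_*\leq K$. Let $\ph,\tilde\ph$ be weights. In {\rm(c)} and {\rm(e)}, assume that the increments of $\ph$ are at most $M-1$.
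\begin{enumerate}
\item $\norm{\e^\ph J_V(t,s)\e^{-\ph}}\leq\e^{CK^2}$ for $0\leq t-s\leq1$.
\item $\norm{\e^\ph(J_V-J_{V'})\e^{-\tilde\ph}}\leq\e^{CK^2}\norm{\e^{\ph-\tilde\ph}(V-V')}_*$.
\item If $V-V'$ is supported in $r$ columns, then for $\Gamma\geq1$,
\[
\sum_n\log\Bigl(1+\Gamma s_n\bigl(\e^\ph(J_V-J_{V'})\e^{-\ph}\bigr)\Bigr)\leq Cr(K^2+\log\Gamma)^3\;.
\]
\item $\norm{\e^\ph(J_V-J_V^0)\e^{-\ph}}\leq\e^{CK^2}\eps^{1/4}$.
\item If $V-V_*$ has norm at most $\delta\leq c$ in $L_t^2L_x^1(\alpha)$ for every cell $\alpha$, then $\norm{\e^\ph(J_V-J_{V_*})\e^{-\ph}}\leq C\delta$. Here $c$ and $C$ do not depend on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=\e^\ph v$ with $\norm{w(0)}=1$. Gronwall's lemma applied to~\eqref{eq:energy} gives (a), and also
\begin{equation}\label{eq:diss}
\int_0^1\norm{w_\perp}_{H^1}^2\,\dd t\leq\eps\,\e^{CK^2}\;.
\end{equation}

For (b), let $\tilde v$ be the solution for $V'$. The difference of the two solutions solves~\eqref{eq:lin} with source $(V-V')\tilde v$. In the energy inequality for this difference, the source contributes at most $C\norm{\e^{\ph-\tilde\ph}(V-V')}_*\norm{\e^{\tilde\ph}\tilde v}_{H^1}\norm w_{H^1}$. We conclude by Young's inequality and~\eqref{eq:diss}.

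In the proof of (c), all operators are conjugated by $\e^\ph$. For an integer $a\geq1$, let $S$ and $S'$ consist of the columns within distance $a$ and $2a$ of the support of $V-V'$. By (b), with $\ph-\tilde\ph$ the distance to that support, $\norm{(J_V-J_{V'})1_{S^c}}\leq\e^{CK^2-a}$. Let $\tilde J$ be the propagator for $V-a1_{(S')^c}$. The additional damping preserves (a), so Duhamel's formula gives $\norm{(J_V-\tilde J)1_S}\leq a\e^{CK^2-a}$.

By Lemma~\ref{lem:gap}, the form $\sum_jq_j(v)+a\norm{1_{(S')^c}v}^2$ has at most $n_0=\lceil Cra^2\rceil$ eigenvalues below $a$. Lemma~\ref{lem:trace} and~\eqref{eq:energy} yield
\[
s_{2n_0}(\tilde J)^{2n_0}\leq\exp\{2n_0CK^2-n_0a\}\;.
\]
The same holds for $V'$. Hence $s_n(J_V-J_{V'})\leq\e^{CK^2-a/2}$ for $n\geq4n_0$. As $a$ is arbitrary, $s_n(J_V-J_{V'})\leq\exp\{CK^2-c\sqrt{n/r}\}$ for all $n$, and (c) follows by summation.

For (d), the coefficients $w_j=\langle w,e_j\rangle$ satisfy the equation defining $J_V^0$, up to an error bounded by $\eps\norm w_{L^2(I_j)}+CK\norm{w_\perp}_{H^1(I_j)}$. By~\eqref{eq:diss}, this settles the slow components. Together with~\eqref{eq:energy}, it also gives
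\[
\frac{\dd}{\dd t}\norm{w_\perp}^2=\frac{\dd}{\dd t}\bigl(\norm w^2-\norm{\Pi w}^2\bigr)\leq\e^{CK^2}\bigl(1+\norm{w_\perp}_{H^1}\bigr)\;.
\]
Integrate from $s$ to $1$, average over $s\in[1-\sqrt\eps,1]$ and use~\eqref{eq:diss}. This gives $\norm{w_\perp(1)}^2\leq\e^{CK^2}\sqrt\eps$.

For (e), let $\norm v_{(j)}$ be the norm of $L_t^\infty L_x^2\cap L_t^4L_x^\infty$ on the cell $(0,j)$. Consider the equation with potential $V_*$, with initial value $v_0$ and source $F$ both supported in $I_i$. The energy estimate with weight $M\operatorname{dist}(\cdot,i)$ and~\eqref{eq:Agmon} give
\[
\norm v_{(j)}\leq C\e^{-M\operatorname{dist}(i,j)}\bigl(\norm{v_0}+\norm F_{L_t^{4/3}L_x^1}\bigr)\;.
\]
Now let $v$ and $v_*$ be the solutions for $V$ and $V_*$ with the same, arbitrary initial value $v_0$. Put $Y(v)^2=\sum_j\e^{2\ph_j}\norm v_{(j)}^2$, which is finite. On the cell $(0,i)$, the source $(V-V_*)v$ has norm at most $\delta\norm v_{(i)}$ in $L_t^{4/3}L_x^1$. By linearity and Schur's test, $Y(v_*)\leq C\norm{\e^\ph v_0}$ and $Y(v-v_*)\leq C\delta Y(v)$. This implies (e).
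\end{proof}

We now define an operator on $\ell^2(\Z,L^2(\T))$ by
\[
(H_V\psi)(k)=\psi(k+1)-J_V(k+1,k)\psi(k)\;.
\]
This space is the orthogonal sum over cells $\alpha=(k,j)$ of the spaces $L^2(I_j)$, with projections $1_\alpha$. Let $d$ be the sup distance on $\Z\times\Z/N\Z$. For $0\leq\kappa\leq m_0$, set
\[
\norm A_\kappa=\sup_\ph\norm{\e^\ph A\e^{-\ph}}\;,
\]
where $\ph$ runs over bounded $\kappa$-Lipschitz functions of the cell. This norm is submultiplicative and increases with $\kappa$. It satisfies $\norm{1_\alpha A1_{\alpha'}}\leq\norm A_\kappa\e^{-\kappa d(\alpha,\alpha')}$. Conversely, by Schur's test, the bound $\norm{1_\alpha A1_{\alpha'}}\leq\e^{-\kappa d(\alpha,\alpha')}$ implies $\norm A_{\kappa-\delta}\leq C\delta^{-2}$.

Let $A_*$ be the exponential of the matrix~\eqref{eq:saddle}.

\begin{cor}[Fields close to the reference field]\label{cor:ref}
Let $\eta$ be small enough. If $[u-u_*]_\alpha\leq\eta$ for all $\alpha$ and $\norm{Q(u)}_*<\infty$, then $\norm{H_{Q(u)}^{-1}}_{m_0}\leq C$.
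\end{cor}

\begin{proof}
If all propagators are replaced by $A_*\Pi$, whose spectrum is $\{0,\e^{-\lambda_*},\e^{\lambda_*}\}$, the bound follows by summing geometric series, since $m_0<\lambda_*$. By Lemma~\ref{lem:lin}(d) and (e), this replacement changes the operator by at most $C(\eps^{1/4}+\eta)$ in $\norm\cdot_{m_0}$.
\end{proof}

\begin{lemma}[Patching]\label{lem:patch}
Let $L$ be large, $\delta=L^{-1/4}$ and $m\leq\kappa\leq m_0$. Suppose the cells are partitioned into sets $b$. For each $b$, let $V_b$ agree with $V$ on all cells within distance $L$ of $b$. If $\norm V_*,\norm{V_b}_*\leq L^{1/4}$ and $\norm{H_{V_b}^{-1}}_\kappa\leq2\e^{\sqrt L}$ for all $b$, then $\norm{H_V^{-1}}_{\kappa-\delta}\leq\e^L$.
\end{lemma}

\begin{proof}
Let $G=\sum_bH_{V_b}^{-1}1_b$, so that $\norm G_{\kappa-\delta}\leq C\delta^{-2}\e^{\sqrt L}$. We have $H_VG=1+T$ with $T=\sum_b(H_V-H_{V_b})H_{V_b}^{-1}1_b$. For $\alpha'\in b$, apply Lemma~\ref{lem:lin}(b) with $\tilde\ph=\kappa d(\cdot,\alpha')$ and $\ph=(\kappa-\delta/2)d(\cdot,\alpha')$, truncating the distance at a large value. This gives
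\[
\norm{1_\alpha T1_{\alpha'}}\leq\e^{C\sqrt L-\delta L/2}\,\e^{-(\kappa-\delta/2)d(\alpha,\alpha')}\;.
\]
Hence $\norm T_{\kappa-\delta}\leq\frac12$, and $G(1+T)^{-1}$ is a right inverse with the required bound. A left inverse is obtained in the same way from $\sum_b1_bH_{V_b}^{-1}$.
\end{proof}

\subsection{Stochastic case}

Let $L$ be an integer, and let $\zeta$ solve~\eqref{eq:SDE} from an arbitrary value at time $-1$. Define a path $\xi$ equal to $z_*$ outside $[0,3L)$. On each interval $[iL,(i+1)L)$, $i=0,1,2$, we make one of three deterministic choices: $\xi=\zeta$, or $\xi=\cR^0\zeta$ on every unit subinterval, or $\xi=z_*$. Let $A_k$ be the propagator of $\varkappa+\nu Q(\xi)$ over $[k,k+1]$. Define $\bar H$ on $\ell^2(\Z,\R^2)$ by $(\bar H\psi)(k)=\psi(k+1)-A_k\psi(k)$.

\begin{lemma}[Hyperbolicity in one well]\label{lem:one}
If $\eta$ is small enough, then for every $q$,
\[
\PP\bigl\{\norm{\bar H^{-1}}_{m_0}>\e^{L^{1/3}}\bigr\}\leq C_qL^{-q}\;.
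\]
\end{lemma}

\begin{proof}
Call an event likely if its complement has probability at most $C_qL^{-q}$ for all $q$. Fix $m'$ and $\delta>0$ with $m_0+\delta<m'<\min\{\lambda,\lambda_*\}$, and let $\gamma=L^{1/4}$. Let $\vu$ and $\vs$ be non-zero solutions of $v(k+1)=A_kv(k)$. We take $\vu$ on the unstable axis of $A_*$ for $k\leq0$, and $\vs$ on its stable axis for $k\geq3L$. We claim that it is likely that for all $k\leq l$,
\begin{equation}\label{eq:three}
\prod_{i=k}^{l-1}\det A_i\leq\e^{\delta(l-k)+C\gamma}\;,\quad
\frac{|\vu(l)|}{|\vu(k)|}\geq\e^{m'(l-k)-C\gamma}\;,\quad
\sin\angle(\vu(k),\vs(k))\geq\e^{-C\gamma}\;.
\end{equation}
The time axis splits into at most five maximal intervals, called runs, on which the first choice is made throughout (true runs) or not at all. It suffices to prove~\eqref{eq:three} on each run.

\emph{Step 1: the projective process.} As in Proposition~\ref{prop:perp}, $\sup_{[k,k+1]}|\zeta|=\Os(1)$ conditionally on $\cF_{k-1}$. Consider $(\zeta,\Theta)$, where $\Theta$ is the direction of a solution of the linearisation of~\eqref{eq:SDE}. The Laplacian of $Q(z)$ with respect to $z$ is multiplication by $-8\varkappa$, which turns every direction. Hence the parabolic H\"ormander condition holds.

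The process is also approximately controllable. Indeed, $\zeta$ can follow any smooth path, and holding it at a large real value $s$ for a time $t/s^2$ approximately applies $\e^{t\nu Q(1)}$. The eigenvalues $-2\pm\ii\sqrt{3\beta^2-1}$ of $Q(1)$ are not real, so every direction can be reached. Thus $(\zeta,\Theta)$ has a unique invariant probability measure.

For each $R_0$, its time-one density is bounded on $\{|z|\leq R_0\}$, uniformly in the starting point. This is because the densities have unit mass and solve a fixed hypoelliptic forward equation, on whose solutions the local $L^1$ and $\mathcal C^\infty$ topologies coincide.

\emph{Step 2: growth on true runs.} There, the logarithms of the first two quantities in~\eqref{eq:three} are time integrals of continuous functions $F(\zeta,\Theta)$ with $|F|\leq C(1+|\zeta|^2)$. For the second one, the stationary mean $\bar F$ equals $\lambda$, by the Furstenberg--Khasminskii formula. For the first one, $F=2-4r$ with $r=\nu|\zeta|^2$. The stationary law of $r$ is a Gaussian centred at $1$ and conditioned to be positive, so that $\bar F<0$.

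Fix $\delta'>0$. By the uniform moment bounds and uniqueness of the invariant measure, the Krylov--Bogoliubov argument provides an integer $T\geq1$ such that $|\E\int_1^{T+1}F\,\dd t-T\bar F|\leq\delta'T$ for all starting points at time $0$. Cut $[k+1,l]$ into intervals of length $T$ and a remainder. From the integral over each interval, subtract its conditional expectation one time unit before the interval begins. The even and the odd terms then form two sequences of martingale differences, with bounded moments of all orders. Burkholder's inequality gives, for every $a\geq2$,
\[
\PP\Bigl\{\Bigl|\int_k^l(F-\bar F)\,\dd t\Bigr|>2\delta'(l-k)+\gamma\Bigr\}\leq\frac{C_a(l-k)^{a/2}}{(\delta'(l-k)+\gamma)^a}\leq C_a\gamma^{-a/2}\;.
\]
For small $\delta'$, a union bound over $k,l$ proves the first two estimates on true runs.

\emph{Step 3: angles on true runs.} On the other runs, $A_k$ is within $C\eta$ of $A_*$. Extend such a run by $A_*$ to a bi-infinite sequence. For small $\eta$, the usual cone argument gives two invariant families of lines, close to the axes of $A_*$, which we call the unstable and stable lines of the run. At each step they are respectively expanded and contracted by a factor at least $\e^{m'}$, and $\det A_k\leq\e^\delta$. The stable line at time $k$ depends only on the $A_i$ with $i\geq k$.

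Choose $R_0$ such that $\PP\{|\zeta(k)|\leq R_0\mid\cF_{k-1}\}\geq\frac12$. It is likely that $\log\norm{A_k^{\pm1}}\leq L^{1/8}$ for all $k$, and that every subinterval of $[0,3L]$ of length $L^{1/8}$ contains an integer $k$ with $|\zeta(k)|\leq R_0$. Suppose $[k-1,k]$ lies in a true run, and let $E$ be a line that is a function of $\zeta|_{[k,\infty)}$. Given $\cF_k$, the law of $E$ depends only on $\zeta(k)$. Since $\vu$ is adapted, the density bound of Step~1 yields
\[
\PP\bigl\{|\zeta(k)|\leq R_0,\ \sin\angle(\vu(k),E)\leq\e^{-\gamma}\bigr\}\leq C\e^{-\gamma}\;.
\]
Apply this to the direction of $\vs(k)$, and to the pull-back to time $k$ of the stable line of the next run. One step changes the sine of an angle by a factor at most $\exp(2L^{1/8})$. It is therefore likely that both sines exceed $\e^{-C\gamma}$ throughout each true run, endpoints included.

\emph{Step 4: the other runs.} Use coordinates along the unstable and stable lines of the run. The matrices become diagonal, and norms and angles change by bounded factors. On the first run, $\vu$ lies on the unstable line. On a later run, its unstable component is initially at least a proportion $\e^{-C\gamma}$ of its norm by Step~3, and this proportion increases. The second estimate in~\eqref{eq:three} follows.

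Slopes are multiplied by a common decreasing factor $\varrho>0$. The sine of the angle between lines of slopes $\varrho a$ and $\varrho a'$ is
\[
\varrho|a-a'|\,(1+\varrho^2a^2)^{-1/2}(1+\varrho^2a'^2)^{-1/2}\;,
\]
and its logarithm is concave in $\log\varrho$. On a bounded run the minimum is thus attained at an endpoint. The same holds on the two unbounded runs, where $\vu$, respectively $\vs$, is a coordinate axis. If there is no true run, the angle is bounded below. This proves~\eqref{eq:three}.

\emph{Step 5: the inverse.} Since $\vu$ and $\vs$ are independent, $\bar H$ is injective. Given $y=a\vu(l)+a'\vs(l)$, the solution of $\bar H\psi=1_{\{l-1\}}y$ equals $-a\vu(k)$ for $k<l$ and $a'\vs(k)$ for $k\geq l$. The area spanned by $\vu(k)$ and $\vs(k)$ is multiplied by $\det A_k$ at each step. Hence~\eqref{eq:three} gives $|\psi(k)|\leq\e^{C\gamma-(m'-\delta)|k-l|}|y|$ in both cases. Schur's test concludes the proof.
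\end{proof}

We now fix $\eta$ such that Corollary~\ref{cor:ref} and Lemma~\ref{lem:one} hold.

\section{Proofs: induction on scales}\label{sec:msa}

Let $L_0$ be a large integer, and set
\[
L_{n+1}=L_n^{120}\;,\qquad m_{n+1}=m_n-L_n^{-1/4}\;,\qquad p=480\;.
\]
For large $L_0$, all $m_n$ exceed $m$. Cut the time axis at the multiples of $L_n$. Cut $\Z/N\Z$ at $0$ and at the multiples of $L_n$ in $[0,N-L_n]$. The products of the resulting intervals are the \emph{$n$-blocks}. Their width lies in $[L_n,2L_n)$, unless they go around the whole circle, and each $(n+1)$-block is a union of $n$-blocks. For an $n$-block $b$, let $\hat b$ be the union of $b$ and its at most eight neighbours.

A \emph{pattern} $\pi$ labels each cell as \emph{true}, \emph{repaired} or \emph{reference}. The field $u^\pi$ is equal to $u$, $\cR u$ or $u_*$ accordingly, and $H^\pi=H_{Q(u^\pi)}$. A pattern \emph{on $\hat b$} is one that is constant on each $n$-block and has the label reference outside $\hat b$. There are at most $3^9$ of them, and we put
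\[
\Gamma_b(u)=\max_{\pi\text{ on }\hat b}\norm{(H^\pi)^{-1}}_{m_n}\;.
\]

\begin{prop}\label{prop:msa}
There exist $L_0$ and $\eps_0$ such that the following holds for all $\eps\leq\eps_0$, $N\geq1$ and $n\geq0$. For any $n$-block $b$, and any solution started at an integer time at least $L_n$ before the beginning of $\hat b$,
\begin{equation}\label{eq:Hn}
\PP\bigl\{\Gamma_b(u)>\e^{\sqrt{L_n}}\bigr\}\leq L_n^{-p}\;.
\end{equation}
\end{prop}

The induction step will hold for all $L_0$ above a threshold independent of $\eps$ and $N$. We may therefore choose $L_0$ first, and $\eps_0$ afterwards.

\subsection{The first scale}

\begin{lemma}\label{lem:first}
For every large $L_0$, there is $\eps_0>0$ such that~\eqref{eq:Hn} holds for $n=0$.
\end{lemma}

\begin{proof}
For each of the at most $6L_0$ columns of $\hat b$, let $\zeta_j$ solve~\eqref{eq:SDE} and agree with $z_j$ one time unit before $\hat b$ begins. Projecting~\eqref{eq:SPDE} on $e_j$ shows that $z_j$ satisfies~\eqref{eq:SDE}, up to a drift bounded by
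\[
C\eps\bigl(1+\norm u_{L^2(I_j)}^3\bigr)+C\norm u_{L^4(I_j)}^2\norm{u_\perp}_{L^2(I_j)}\;.
\]
By Proposition~\ref{prop:perp}, the integral of this drift over a unit interval is $\Os(\eps^{1/4})$. Gronwall's lemma and the same proposition imply that $[u-\zeta_je_j]_\alpha\to0$ in probability as $\eps\to0$, for every cell $\alpha=(k,j)$ of $\hat b$. By Lemma~\ref{lem:repair}, $[\cR u-(\cR^0\zeta_j)e_j]_\alpha\to0$ as well, and $\norm{Q(u^\pi)}_*$ is bounded in probability. All these statements are uniform in $N$, $b$ and the initial condition.

Let $\tilde H^\pi$ act as the time shift on transverse parts. On the coefficient of $e_j$, let it act as the operator $\bar H$ of Lemma~\ref{lem:one}, built from $\zeta_j$ and the labels in column $j$. By Lemma~\ref{lem:lin}(d), $\norm{H^\pi-\tilde H^\pi}_{m_0}\to0$ in probability, with the same uniformity. By Lemma~\ref{lem:one}, for large $L_0$, we have $\norm{(\tilde H^\pi)^{-1}}_{m_0}\leq\exp(L_0^{1/3})$ for all $\pi$ on $\hat b$, with probability at least $1-\frac12L_0^{-p}$. A Neumann series gives the result.
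\end{proof}

\subsection{The induction step}

Assume~\eqref{eq:Hn} at level $n$, and write $L=L_n$ and $L'=L_{n+1}$. Fix an $(n+1)$-block $B$ and a solution started at least $L'$ before $\hat B$. Choose $\theta\in(0,\frac1{10})$ such that for $X=L^\theta$ and large $L$, all the quantities $CX^C$ in Lemma~\ref{lem:repair} are at most $L^{1/10}$. Call a cell \emph{tame} if $X_\alpha(u)\leq L^\theta$. A given cell, beginning at least one time unit after the initial time, fails to be tame with probability at most $C_qL^{-q}$, for every $q$. If all cells not labelled reference are tame, then $\norm{Q(u^\pi)}_*\leq L^{1/4}$.

Call an $n$-block $b$ \emph{relevant} if $\hat b$ meets $\hat B$, and \emph{bad} if it is relevant and $\Gamma_b(u)>2\e^{\sqrt L}$. There are at most $(L')^2$ relevant blocks.

\begin{lemma}[Bad blocks are few]\label{lem:few}
With probability at least $1-3(L')^{-2p}$, the union of the sets $\hat b$ over bad blocks $b$ contains at most $L^5$ cells.
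\end{lemma}

\begin{proof}
The blocks with time interval $[iL,(i+1)L)$ form row $i$. Consider relevant blocks $b_1,\dots,b_p$. If their rows are pairwise at least $4$ apart, the Markov property and~\eqref{eq:Hn} show that all of them are bad with probability at most $L^{-p^2}$.

Suppose instead that they lie in the same row $i$, at mutual distances at least $3L^3$. Let $U_a$ be the union of the columns within distance $L^3+1$ of $\hat b_a$. These sets are disjoint. Let $u^a$ coincide with $u$ up to time $s=(i-2)L$. After that time, let it be driven by $W$ in $U_a$, and by its own independent copy of $W$ elsewhere. Each $u^a$ has the law of $u$, and the $u^a$ are independent given $\cF_s$.

Assume that all cells of $[s,s+4L)\times U_a$ are tame for $u$ and for $u^a$. In this region, $v=u-u^a$ solves~\eqref{eq:lin} with potential $\int_0^1Q(\tau u+(1-\tau)u^a)\,\dd\tau$, and $v(s)=0$. Let $\ph$ be the weight given by the distance to the columns of $\hat b_a$, and take $\rho=(\e^{-\ph}-\e^{-L^3})_+$. Then $\ell|\rho'|\leq2(\rho+\e^{-L^3})1_{U_a}$, and~\eqref{eq:energy} gives
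\[
\frac{\dd}{\dd t}\norm{\rho v}^2\leq C\sqrt L\,\norm{\rho v}^2+CL^4\e^{-2L^3}\;.
\]
Hence $\norm{v(t)}_{L^2(I_j)}\leq\e^{-L^2}$ throughout $\hat b_a$. By Lemmas~\ref{lem:repair}(c) and~\ref{lem:lin}(b), for each $\pi$ on $\hat b_a$, the operators $H^\pi$ for $u$ and $u^a$ differ by at most $\e^{-L}$ in $\norm\cdot_{m_n}$. So if $b_a$ is bad, then $\Gamma_{b_a}(u^a)>\e^{\sqrt L}$. By conditional independence, all $p$ blocks are bad with probability at most $L^{-p^2}+C_qL^{-q}\leq2L^{-p^2}$.

There are at most $(L')^{2p}$ tuples, and $L^{-p^2}=(L')^{-4p}$. With the stated probability, no tuple of either kind consists only of bad blocks. The bad blocks then lie in at most $7p$ rows, each containing at most $CpL^2$ of them. Each $\hat b$ has at most $18L^2$ cells, and the claim follows.
\end{proof}

Given a pattern $\pi$ on $\hat B$ and a set $R$ of true cells, let $\pi_R$ be obtained by relabelling the cells of $R$ as repaired. The next estimate shows that undoing a repair is unlikely to create a strong resonance.

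\begin{lemma}[Resonances are rare]\label{lem:wegner}
Fix $\pi$ and $R$ with $|R|\leq L^5$. Let $\Omega_R$ be the set of continuous fields for which all cells of $\hat B$ are tame and
\[
\norm{(H^{\pi_R})^{-1}}_{m_{n+1}}\leq\e^L\;,\qquad\norm{(H^\pi)^{-1}}_{m_{n+1}}>\e^{L^{60}}\;.
\]
Then $\PP\{u\in\Omega_R\}\leq\e^{-L^6}$.
\end{lemma}

\begin{proof}
We may assume $R\neq\emptyset$. Equip $E=\bigoplus_{\alpha\in R}E_\alpha(L^\theta)$ with the norm of $\cK$. Its dimension $D$ is at most $L^6$. Let $\mathbb U$ be the uniform probability measure on its unit ball. We first show that for every field $u$,
\begin{equation}\label{eq:fibre}
\mathbb U\{h\colon u+h\in\Omega_R\}\leq\e^{-L^7}\;.
\end{equation}
We may assume that $u_1=u+h_1\in\Omega_R$ for some $h_1$ in the unit ball. Let $H(h)=H_{Q(u^\pi+h)}$, which is defined and analytic on the complexification of $E$. Shifts in $E$ do not affect cells outside $R$. So for real $h$, $H(h)$ is the operator $H^\pi$ of the field $u+h$. Put
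\[
h_*=h_1+\sum_{\alpha\in R}1_\alpha(\cR u_1-u_1)\;.
\]
By Lemma~\ref{lem:repair}(c), $h_*\in E$ and $\norm{h_*}_\cK\leq L^3-1$. Moreover, $H(h_*)$ is the operator $H^{\pi_R}$ of $u_1$, so its inverse has norm at most $\e^L$. Define
\[
T(h)=H(h_*)^{-1}\bigl(H(h)-H(h_*)\bigr)\;,\qquad F(h)=\det\bigl(1+T(h)\bigr)\;.
\]
For complex $h$ with $\norm{h-h_*}_\cK\leq6L^3$, apply Lemma~\ref{lem:lin}(c) at each time step, with $K=CL^6$ and $\Gamma=\e^L$. For any bounded $m_{n+1}$-Lipschitz $\ph$, we obtain
\[
\sum_i\log\bigl(1+s_i(\e^\ph T(h)\e^{-\ph})\bigr)\leq CL^5L^{36}\leq L^{42}\;.
\]
Thus $F$ is analytic, $F(h_*)=1$ and $\log|F|\leq L^{42}$. The determinant is unchanged by conjugation, so Lemma~\ref{lem:det} gives
\[
\norm{H(h)^{-1}}_{m_{n+1}}\leq\e^{L+L^{42}}/|F(h)|\;.
\]
Consequently $|F(h)|\leq\exp(-L^{50})$ on the set in~\eqref{eq:fibre}.

For each real unit vector $\omega\in E$, Lemma~\ref{lem:Cartan} shows that the set of $s\in[0,1]$ with $|F(h_*+sL^3\omega)|\leq\exp(-L^{50})$ has measure at most $C\exp(-L^8)$. The ball of radius $L^3$ around $h_*$ contains the unit ball. In polar coordinates around $h_*$, the left-hand side of~\eqref{eq:fibre} is therefore at most $CDL^{3D}\exp(-L^8)$. This proves~\eqref{eq:fibre}.

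Now let $u$ be the solution, and fix $h$ in the unit ball. The field $\tilde u=u+h$ solves~\eqref{eq:SPDE} with the additional adapted drift
\[
a=\partial_th-\eps^{-1}\cL h+f(\tilde u-h)-f(\tilde u)\;,
\]
which is supported in $R$. Switch this drift off when $\int\norm a^2\,\dd t$ reaches $\sigma^2L$, and let $\hat u$ solve the equation with the stopped drift. By Girsanov's theorem, there is a probability measure $\mathbb Q$ with $\E(\dd\mathbb Q/\dd\PP)^2\leq\e^L$, under which $\hat u$ has the original law of $u$.

Up to the stopping time, $\hat u=\tilde u$. If $\hat u\in\Omega_R$, then $\norm{\hat u}_{L^4(\alpha)}\leq L^\theta$ for $\alpha\in R$, so that up to this time $\int\norm a^2\,\dd t\leq CL^{4\theta}<\sigma^2L$. The drift is then never switched off, and $u+h\in\Omega_R$. By the Cauchy--Schwarz inequality,
\[
\PP\{u\in\Omega_R\}^2\leq\mathbb Q\{u+h\in\Omega_R\}^2\leq\e^L\,\PP\{u+h\in\Omega_R\}\;.
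\]
It remains to integrate with respect to $\mathbb U$ and to use~\eqref{eq:fibre}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:msa}]
By Lemma~\ref{lem:first}, it is enough to pass from $n$ to $n+1$. Suppose that all cells of $\hat B$ are tame and that the event of Lemma~\ref{lem:few} occurs. Given $\pi$ on $\hat B$, let $R$ be the set of true cells belonging to $\hat b$ for some bad $b$. Then $|R|\leq L^5$, and $\pi_R$ is constant on $n$-blocks.

For each $n$-block $b$, keep the labels of $\pi_R$ on $\hat b$, use the label reference elsewhere, and call the resulting potential $V_b$. If $b$ is relevant and not bad, then $\norm{H_{V_b}^{-1}}_{m_n}\leq2\e^{\sqrt L}$ by definition. Otherwise no true cell remains in $\hat b$, and the same bound follows from Lemma~\ref{lem:repair}(a) and Corollary~\ref{cor:ref}. Lemma~\ref{lem:patch} thus gives $\norm{(H^{\pi_R})^{-1}}_{m_{n+1}}\leq\e^L$.

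Since $\sqrt{L'}=L^{60}$, the inequality $\Gamma_B(u)>\e^{\sqrt{L'}}$ now forces $u\in\Omega_R$ for some $\pi$ and $R$. Summing over all possibilities, we find
\[
\PP\bigl\{\Gamma_B(u)>\e^{\sqrt{L'}}\bigr\}\leq C_q(L')^2L^{-q}+3(L')^{-2p}+3^9\bigl(19(L')^2\bigr)^{L^5}\e^{-L^6}\;.
\]
For large $q$ and $L_0$, this is at most $(L')^{-p}$.
\end{proof}

\subsection{Lyapunov exponents}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The operator $J_{V_*}$ is within $C\eps^{1/4}$ of the self-adjoint operator $A_*\Pi$. It therefore has no spectrum on the unit circle. Its spectral subspaces $E^{\mathrm u}$ and $E^{\mathrm s}$, for the exterior and the interior of the circle, have projections of norm at most $2$, and $\dim E^{\mathrm u}=N$.

Let $u$ be stationary and ergodic, and take $n$ so large that $L=L_n>N$. Let $\pi$ be true on the block $[0,L)\times\T$ and reference elsewhere, and put $J=J_{Q(u)}(L,0)$. By Proposition~\ref{prop:msa}, $\norm{(H^\pi)^{-1}}_m\leq\e^{\sqrt L}$ with probability at least $1-L^{-p}$. We work on this event, and use that square-summable backward and forward orbits of $J_{V_*}$ lie in $E^{\mathrm u}$ and $E^{\mathrm s}$ respectively.

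For $y\in E^{\mathrm u}$, let $H^\pi\psi=1_{\{L-1\}}y$. Then $\psi(L)=J\psi(0)+y$ belongs to $E^{\mathrm s}$, so that
\[
\norm y\leq2\norm{J\psi(0)}\;,\qquad\norm{\psi(0)}\leq\e^{\sqrt L-m(L-1)}\norm y\;.
\]
The vectors $\psi(0)$ form a space of dimension $N$. Hence $s_N(J)\geq c\,\e^{mL-\sqrt L}$.

For $y\in E^{\mathrm s}$, let $H^\pi\psi=1_{\{-1\}}y$. Then $\psi(0)-y\in E^{\mathrm u}$, so the vectors $\psi(0)$ form a closed space of codimension $N$. On this space,
\[
\norm{J\psi(0)}=\norm{\psi(L)}\leq\e^{\sqrt L-mL}\norm y\leq2\e^{\sqrt L-mL}\norm{\psi(0)}\;.
\]
Hence $s_{N+1}(J)\leq2\e^{\sqrt L-mL}$. Letting $n\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
The lower bounds follow from Theorem~\ref{thm:main}. Let $a_j(t)=C(1+\norm{u(t)}_{L^2(I_j)}^4)$. By~\eqref{eq:energy}, the quadratic form of the generator of~\eqref{eq:lin} is at most
\[
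-\norm v^2+\sum_j\bigl[a_j\norm v_{L^2(I_j)}^2-q_j(v)\bigr]\;.
\]
By Lemma~\ref{lem:gap}, the positive eigenvalues of the $j$th bracket have sum at most $Ca_j^{3/2}$. Lemma~\ref{lem:trace}, the ergodic theorem and Proposition~\ref{prop:perp} give $\lambda_1+\dots+\lambda_n\leq CN-n$ for every $n$. Both upper bounds follow.
\end{proof}

\appendix
\section{Some classical inequalities}\label{app}

The first inequality is the trace bound for volume elements; see~\cite[Chapter~V]{Te}.

\begin{lemma}[Growth of volumes]\label{lem:trace}
Let $J(t)$ be the propagator of a linear parabolic equation $\partial_tv=A(t)v$. Assume that $\sum_{i=1}^n\operatorname{Re}\langle A(t)v_i,v_i\rangle\leq a(t)$ for all orthonormal $v_1,\dots,v_n$ in the form domain. Then $\prod_{i=1}^ns_i(J(t))\leq\exp\int_0^ta(s)\,\dd s$.
\end{lemma}

The second one is a form of Cramer's rule; see~\cite[Chapter~V, Theorem~5.1]{GK}.

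\begin{lemma}[Fredholm determinants]\label{lem:det}
Let $T$ be of trace class and $P=\prod_i(1+s_i(T))$. Then $|\det(1+T)|\leq P$. If the determinant is not zero, then $\norm{(1+T)^{-1}}\leq P/|\det(1+T)|$.
\end{lemma}

The last one follows from Cartan's minimum modulus theorem; see~\cite[Lecture~11]{Le}.

\begin{lemma}[Cartan's estimate]\label{lem:Cartan}
Let $F$ be analytic in $\{|s|<6\}$, with $F(0)=1$ and $\log|F|\leq A$, where $A>0$. For $t>0$, the set $\{s\in[0,1]\colon|F(s)|\leq\e^{-t}\}$ has Lebesgue measure at most $C\e^{-t/A}$, with an absolute constant $C$.
\end{lemma}

{\small
\begin{thebibliography}{99}
\bibitem{Ba} P.~H. Baxendale. Lyapunov exponents and shear-induced chaos for a Hopf bifurcation with additive noise. arXiv:2312.03962.
\bibitem{BBPS} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith. A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations. \emph{Invent. Math.} 227, 2022.
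\bibitem{BPS} J.~Bedrossian and S.~Punshon-Smith. Chaos in stochastic 2d Galerkin-Navier-Stokes. \emph{Comm. Math. Phys.} 405, 2024.
\bibitem{BN} N.~Berglund and R.~Nader. Stochastic resonance in stochastic PDEs. arXiv preprint, July 2021.
\bibitem{Bo} J.~Bourgain. An approach to Wegner's estimate using subharmonicity. \emph{J. Stat. Phys.} 134, 2009.
\bibitem{BGS} J.~Bourgain, M.~Goldstein and W.~Schlag. Anderson localization for Schr\"odinger operators on $\Z^2$ with quasi-periodic potential. \emph{Acta Math.} 188, 2002.
\bibitem{BS} L.~A. Bunimovich and Ya.~G. Sinai. Spacetime chaos in coupled map lattices. \emph{Nonlinearity} 1, 1988.
\bibitem{ChE} D.~Chemnitz and M.~Engel. Positive Lyapunov exponent in the Hopf normal form with additive noise. arXiv:2212.06547.
\bibitem{CE} P.~Collet and J.-P. Eckmann. Extensive properties of the complex Ginzburg--Landau equation. \emph{Comm. Math. Phys.} 200, 1999.
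\bibitem{CH} M.~C. Cross and P.~C. Hohenberg. Pattern formation outside of equilibrium. \emph{Rev. Mod. Phys.} 65, 1993.
\bibitem{DZ} G.~Da~Prato and J.~Zabczyk. \emph{Ergodicity for Infinite Dimensional Systems}. Cambridge University Press, 1996.
\bibitem{DK} H.~von Dreifus and A.~Klein. A new proof of localization in the Anderson tight binding model. \emph{Comm. Math. Phys.} 124, 1989.
\bibitem{EMPE} D.~A. Egolf, I.~V. Melnikov, W.~Pesch and R.~E. Ecke. Mechanisms of extensive spatiotemporal chaos in Rayleigh--B\'enard convection. \emph{Nature} 404, 2000.
\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.} 88, 1983.
\bibitem{GT} B.~Gess and P.~Tsatsoulis. Lyapunov exponents and synchronisation by noise for systems of SPDEs. arXiv:2207.09820.
\bibitem{GK} I.~C. Gohberg and M.~G. Krein. \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}. AMS, 1969.
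\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati and J.~Yi. Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations. arXiv:2411.10419.
\bibitem{He} D.~Henry. \emph{Geometric Theory of Semilinear Parabolic Equations}. Springer, 1981.
\bibitem{Le} B.~Ya. Levin. \emph{Lectures on Entire Functions}. AMS, 1996.
\bibitem{LLL} Z.~Lian, R.~Liu and K.~Lu. Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise. arXiv:2608.18075.
\bibitem{Ma} P.~Manneville. Liapounov exponents for the Kuramoto--Sivashinsky model. In \emph{Macroscopic Modelling of Turbulent Flows}, Springer, 1985.
\bibitem{MZ} A.~Mielke and S.~Zelik. Multi-pulse evolution and space-time chaos in dissipative systems. \emph{Mem. Amer. Math. Soc.} 198, 2009.
\bibitem{PR} S.~Punshon-Smith and T.~Rosati. Unique ergodicity of projective cocycles over the 2D stochastic Navier-Stokes equations. arXiv:2609.01697.
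\bibitem{Ro} J.~Rougemont. Space-time invariant measures, entropy, and dimension for stochastic Ginzburg--Landau equations. \emph{Comm. Math. Phys.} 225, 2002.
\bibitem{Ru} D.~Ruelle. Large volume limit of the distribution of characteristic exponents in turbulence. \emph{Comm. Math. Phys.} 87, 1982.
\bibitem{Ru2} D.~Ruelle. Characteristic exponents and invariant manifolds in Hilbert space. \emph{Ann. of Math.} 115, 1982.
\bibitem{Te} R.~Temam. \emph{Infinite-Dimensional Dynamical Systems in Mechanics and Physics}. Springer, second edition, 1997.
\bibitem{TZ} D.~Turaev and S.~Zelik. Analytical proof of space-time chaos in Ginzburg--Landau equations. \emph{Discrete Contin. Dyn. Syst.} 28, 2010.
\end{thebibliography}}

\end{document}
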